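\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{defi}[thm]{\bf Definition}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{ex}[thm]{\bf Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\pf}{\noindent{\bfseries Proof. }}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ot}{\otimes}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\F}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\aff}{\mathrm{aff}}
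\newcommand{\bi}{\mathbf i}
\newcommand{\hT}{\widehat T}

\begin{document}

\title[Fock space representations of arbitrary level]
{Fock space representations of arbitrary level and
the Lascoux-Leclerc-Thibon algorithm for all quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every quantum affine algebra and every dominant integral weight $\la$ of
positive level, we obtain a Fock space representation in which the proper Young
walls form a crystal basis. We give a Lascoux-Leclerc-Thibon algorithm that
expands the global basis of $V(\la)$ in these walls, unitriangularly and with
coefficients in $\Z[q]$. The main step is to prove that the Kirillov-Reshetikhin
module $W^{r,\ell}$ has a global basis and a perfect crystal of level $\ell$.
This is done for a set of nodes $r$ that is nonempty in every affine type and
contains all nodes in the simply-laced types.
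\end{abstract}

\maketitle

\section*{Introduction}

Let $V(\la)$ be an integrable highest weight module over a quantum affine
algebra $U_q(\g)$. Its {\it global basis} is characterized by bar invariance and
by its limit at $q=0$. To compute it, one wants to embed $V(\la)$ in a module
with a combinatorial basis. Lascoux, Leclerc and Thibon \cite{LLT} did this for
the basic representation of type $A_n^{(1)}$, using Young diagrams. Kang and Kwon
\cite{KK} replaced Young diagrams by {\it Young walls}. They constructed a Fock
space, determined its crystal, and generalized the algorithm, for weights of
level $1$ in the types $A_n^{(1)}$, $A_{2n-1}^{(2)}$, $D_n^{(1)}$,
$A_{2n}^{(2)}$, $D_{n+1}^{(2)}$ and $B_n^{(1)}$. They expected that Fock spaces
of higher level could also be built on Young walls.

Combinatorial models of level $1$ Fock space crystals are now known in the other
types as well (see \cite{Pr,La,HJKL}). At higher level, Young walls describe the
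crystal $B(\la)$ in classical types \cite{KL}. In type $A_n^{(1)}$ there are also
algorithms in the larger Fock spaces spanned by multipartitions \cite{Ja,Fa}.
The wedge construction of Kashiwara, Miwa, Petersen and Yung \cite{KMPY} was
carried out there at higher level only for $A_1^{(1)}$. Kashiwara \cite{Kas02}
showed that it works for any finite dimensional module that is {\it good} and has
a {\it perfect} crystal. What has been missing is a supply of such modules.

The goal of this paper is to remove the restrictions on both the type and the
level. For every affine $\g$ and every dominant integral weight $\la$ of positive
level, we obtain a Fock space $\F(\la)$ with a basis of proper Young walls, on
which the divided powers act over $\Z[q,q^{-1}]$ (Theorem \ref{Fock}). For each
reduced wall $Y$ we give an algorithm for the global basis element $G(Y)$, and
prove that
$$G(Y)=Y+\sum_{|Y|\rhd|Z|}G_{Y,Z}(q)Z,\qquad G_{Y,Z}(q)\in q\Z[q]$$
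(Theorem \ref{LLT}).

Most of the work goes into the finite dimensional modules. The
Kirillov-Reshetikhin modules $W^{r,\ell}$ are conjectured to have crystal bases,
with a prediction of when these are perfect \cite{HKOTY}, and they are expected
to be good \cite{Kas05}. Goodness is known for $\ell=1$ \cite{Kas02}. Crystal
bases up to sign have been found family by family \cite{KMN,OS,Na,BS,NS}, and
perfectness is known in nonexceptional types \cite{FOS} and in some exceptional
cases. We prove that $W^{r,\ell}$ is good, with a perfect crystal of level
$\ell$, for every node in a simply-laced or twisted type and every long node in
an untwisted type, except the last node of $A_{2n}^{(2)}$ with $n\ge2$
(Theorem \ref{KR}). This includes all the nodes of $E_7^{(1)}$, $E_8^{(1)}$ and
$E_6^{(2)}$ for which the existence of a crystal basis is listed as open in
\cite{NS}.

The proof studies the translations in the affine braid group. Suitably
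normalized, they are $q$-adic contractions on the nonextremal weight spaces of
$W^{r,\ell}$ (Section 3). This forces the invariant form to be positive definite,
somewhat as in Casselman's criterion for square integrability. It also reduces
the construction of the global basis to the edges of the weight polytope
(Section 4). The passage from a positive integral form to a crystal basis up to
sign is taken from \cite{KMN}, and the induction on the length of a weight is
modelled on \cite[\S6]{Kas02}. Perfectness follows from a Perron-Frobenius
argument of the kind used for fusion rings (Section 5).

Two limitations should be stated. First, a column of our walls is an element of
an affine crystal, and properness is defined by the energy function, as in
\cite{La,HJKL}. We do not draw block patterns, and the action is given by a finite
straightening rule rather than by closed formulas like those of \cite{KK}.
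Second, Theorem \ref{KR} says nothing about the short nodes of untwisted types or
the excluded node of $A_{2n}^{(2)}$. These nodes are not needed for the Fock
spaces.

\section{Quantum Affine Algebras and Crystal Bases}

Let $\g$ be an affine Kac-Moody algebra with index set $I=\{0,\dots,n\}$,
numbered as in \cite{Kac}, so that $\La_0$ has level $1$. Let $W$ be its Weyl
group, $\delta$ the null root and $c$ the canonical central element. We
normalize the invariant form by $(\delta,\la)=\la(c)$. Let $d$ be the least
positive integer for which all $d_i=d(\alpha_i,\alpha_i)/2$ are integers, and put
$q_i=q^{d_i}$ and $p=q^d$. We work over $K=\Q(q)$, with the coproduct
$$\Delta(e_i)=e_i\ot K_i^{-1}+1\ot e_i,\qquad \Delta(f_i)=f_i\ot1+K_i\ot f_i.$$
Put $\A=\Z[q,q^{-1}]$, and let $\A_0\subset K$ be the local ring at $q=0$. The
order of vanishing at $q=0$, extended to an algebraic closure of $K$, is denoted
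by $\val$. We write $U_\A$ for the $\A$-form generated by the divided powers and
the Cartan part, and $U_q'(\g)$ for the algebra without the degree operator.

The weights of a finite dimensional $U'_q(\g)$-module have level $0$ and are taken
modulo $\delta$. They lie in a Euclidean space on which $W$ acts through a finite
Weyl group. The images of the real roots are the {\it classical roots}, and a
{\it chamber} is a Weyl chamber for them. The translation $t_\gamma\in W$ sends a
root $\beta$ to $\beta-(\gamma,\beta)\delta$. Its length is $W$-invariant in
$\gamma$ and is additive on each closed chamber. We call $\gamma\ne0$
{\it regular} if it is orthogonal to no classical root, and {\it subregular} if
the classical roots orthogonal to it span a line.

Let $S_i$ be the action of $s_i$ on a crystal, and put
$\ve(b)=\sum\ve_i(b)\La_i$ and $\vp(b)=\sum\vp_i(b)\La_i$. Inequalities between
such weights are meant coefficientwise. We say that $i$ is {\it active} at $b$ if
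$\ve_i(b)>0$ and $\vp_i(b)>0$. A word $\bi=(i_1,\dots,i_m)$ represents
$s_{i_m}\cdots s_{i_1}$. It {\it blocks} $b$ if some $i_k$ is active at
$S_{i_{k-1}}\cdots S_{i_1}b$. An element is {\it extremal} if no word blocks it.

A global basis $\{G(b)\}$ of a module with $\A$-form $M_\A$ has the following
properties, together with their analogues for $e_i$ and $\vp_i$
\cite[\S2]{Kas02}:
\begin{gather}
\sum_{m\ge k}f_i^{(m)}M_\A=\bigoplus_{\ve_i(b)\ge k}\A\,G(b),\label{G1}\\
f_i^{(k)}G(b)=G(\tf_i^kb)+\sum_{\ve_i(b')>k}c_{b'}G(b')
\quad\text{if }\ve_i(b)=0,\label{G2}
\end{gather}
where the $c_{b'}$ are bar-invariant Laurent polynomials.

\begin{defi}{\rm
A finite dimensional $U'_q(\g)$-module is {\it good} if it has a bar involution,
a crystal basis $(L,B)$ and a global basis, and the weights of the extremal
elements of $B$ form a single $W$-orbit of weights of multiplicity one. The
crystal of a good module is {\it perfect of level $\ell$} if $\ve(b)(c)\ge\ell$
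for all $b$, and both $\ve$ and $\vp$ map $\{b\mid\ve(b)(c)=\ell\}$ bijectively
onto the dominant weights of level $\ell$ modulo $\delta$.}
\end{defi}

Put $\varpi_i=\La_i-\La_i(c)\La_0$ for $i\neq0$.

\begin{prop}\label{known}{\rm(\cite{AK,Kas94,Kas02}; see also \cite{BN})}

{\rm(a)} The fundamental module $W(\varpi_i)$ is good. Its weights lie in the
convex hull of $W\varpi_i$, and each of its extremal global basis vectors
generates the $\A$-span of the global basis over $U_\A$.

{\rm(b)} If $B$ and $B'$ are crystals of good modules, then $B\ot B'$ is
connected and isomorphic to $B'\ot B$.

{\rm(c)} For $\xi$ of level $0$, the universal module $V(\xi)$ generated by an
extremal vector $u_\xi$ has a global basis, which is an $\A$-basis of
$U_\A u_\xi$. Every extremal element of its crystal has weight in $W\xi$ modulo
$\delta$.
\end{prop}

\section{Kirillov-Reshetikhin Modules}

We call a node $r\ne0$ {\it admissible} if $(\alpha_r,\alpha_r)\geq2$, except that
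$r=n$ is excluded in type $A_{2n}^{(2)}$ with $n\ge2$. Every affine type has an
admissible node. Fix one, together with an integer $\ell\geq1$, and put
$V=W(\varpi_r)$ and $\xi=\ell\varpi_r$. Let $w_\eta$ be the global basis vector of
$V$ of weight $\eta\in W\varpi_r$.

Fix a node $i_*$ whose coefficient in $\delta$ is $1$. Let $V\langle a\rangle$ be
$V$ with $e_{i_*}$ and $f_{i_*}$ multiplied by $a$ and $a^{-1}$. Put
$$\cV=V\langle a_1\rangle\ot\cdots\ot V\langle a_\ell\rangle,\qquad
a_j=p^{2j-\ell-1},\qquad w=w_{\varpi_r}^{\ot\ell}.$$
The {\it Kirillov-Reshetikhin module} is $M=W^{r,\ell}=U'_q(\g)w\subset\cV$.

\begin{thm}\label{KR}
For every admissible $r$ and every $\ell\ge1$, the module $W^{r,\ell}$ is good.
Its global basis is an $\A$-basis of $U_\A w$, and its crystal is perfect of level
$\ell$.
\end{thm}

The proof occupies Sections 3--5. We first collect what is known about $M$.
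It is simple, and it has a nondegenerate symmetric form with $(w,w)=1$ such that
distinct weight spaces are orthogonal and
$$(e_ix,y)=(x,q_i^{-1}K_i^{-1}f_iy)$$
(\cite[Proposition 3.4.3]{KMN}, \cite[Proposition 3.6]{OS}). Put $M_\A=U_\A w$.
This lies in $\cV_\A=V_\A^{\ot\ell}$, so its weight space of weight $\xi$ is
$\A w$. Hence $(M_\A,M_\A)\subset\A$. For $y_j$ of weight $\mu_j$, the formula
$$\overline{y_1\ot\cdots\ot y_\ell}
=p^{\sum_{j<k}((\varpi_r,\varpi_r)-(\mu_j,\mu_k))}\,
\overline{y_\ell}\ot\cdots\ot\overline{y_1}$$
defines a bar involution of $\cV$, because $\overline{a_j}=a_{\ell+1-j}$. It fixes
$w$, so it preserves $M$ and $M_\A$.

Let $V|_1$ be the specialization of $V_\A$ at $q=1$, over $\Q$. Let
$M|_1\subset V|_1^{\ot\ell}$ be the specialization of $M\cap\cV_\A$. It has the
same dimension as $M$. Let $\eta_-$ be the antidominant element of $W\varpi_r$.
Let $D_\ell=U(\mathfrak n^+)u$ be the Demazure module of $\g$ generated by an
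extremal vector $u$ of weight $\ell(\La_0+\eta_-)$. Since $r$ is admissible,
translation by $\eta_-$ lies in the extended affine Weyl group. So the highest
weight of $D_\ell$ is $\ell\La'$ modulo $\delta$, where $\La'$ is the image of
$\La_0$ under a diagram automorphism. We filter a cyclic
$U(\mathfrak n^+)$-module by the number of factors $e_0$ applied to its generator.

\begin{prop}\label{Dem}
{\rm(a) (\cite{Kas05})} The module $V|_1$ is generated over $\mathfrak n^+$ by
$w_{\eta_-}$, and $\gr V|_1\cong D_1$, with weights shifted by $\La_0$. The
crystal of $V$ has an element $b$ with $\ve(b)\le\La_0$.

{\rm(b) (\cite{Ch,FL}; \cite{He,KV} in twisted types)} $\dim M=\dim D_\ell$.
\end{prop}

\begin{lem}\label{sym}
We have $M|_1=U(\mathfrak n^+)w_{\eta_-}^{\ot\ell}$ and $\gr M|_1\cong D_\ell$.
In particular, $M|_1$ consists of symmetric tensors, and $M_\A$ specializes onto
it.
\end{lem}

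\pf The module $M'=U(\mathfrak n^+)w_{\eta_-}^{\ot\ell}$ lies in $M|_1$. The
graded module $\gr M'$ maps onto the submodule of $D_1^{\ot\ell}$ generated by
the tensor product of the generators, which is $D_\ell$. Now compare dimensions.
\qed

\section{Translation Operators and Positivity}

On an integrable module, define $T_i$ by
$$T_if_i^{(k)}v=(-1)^{l-k}q_i^{(l-k)(k+1)}f_i^{(l-k)}v
\qquad(e_iv=0,\ \wt(v)(h_i)=l).$$
These are Lusztig's symmetries. On a tensor product of two modules,
\begin{equation}\label{Theta}
T_i=\Big(1+\sum_{k>0}c_k\,e_i^{(k)}\ot f_i^{(k)}\Big)(T_i\ot T_i)
\end{equation}
for some scalars $c_k$ \cite[5.3.4]{Lu}. On the weight space of weight $\mu$, put
$\hT_i=q_i^{-\max(\mu(h_i),0)}T_i$. Then
\begin{equation}\label{hatT}
\hT_if_i^{(k)}v=\pm q_i^{\min(k,l-k)(\max(k,l-k)+1)}f_i^{(l-k)}v.
\end{equation}
The exponent is zero at the two ends of a string and positive elsewhere.

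Let $\bi=(i_1,\dots,i_m)$ be a reduced word for $t_\gamma$, and put
$\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. The classical parts of the
$\beta_k$ are exactly the classical roots $\beta$ with $(\gamma,\beta)>0$. The
operators $T=T_{i_m}\cdots T_{i_1}$ and $\hT=\hT_{i_m}\cdots\hT_{i_1}$ preserve
each weight space of a finite dimensional module. On weight $\mu$,
$$\hT=q^{-\kappa(\mu)}T,\qquad
\kappa(\mu)=\sum_kd_{i_k}\max(\langle\beta_k^\vee,\mu\rangle,0).$$
By \eqref{hatT}, $\hT$ preserves any crystal lattice. Modulo $q$, it kills the
crystal elements blocked by $\bi$ and sends the others to crystal elements, up to
sign.

An {\it edge weight} is a $W$-conjugate of $\xi-k\alpha_r$ for some
$0\le k\le\ell$.

\begin{prop}\label{contract}
Suppose that $\gamma$ is regular and $\mu\notin W\xi$, or that $\gamma$ is
subregular and $\mu$ is not an edge weight. Then every eigenvalue of $\hT$ on
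$M_\mu$ has positive valuation.
\end{prop}

We need one lemma about $V$ and one about the position of $M$ in $\cV$.

\begin{lem}\label{Vlem}
Let $\gamma$ be regular or subregular. If an element $b$ of the crystal of $V$ is
blocked by no power of $\bi$, then $\wt(b)\in W\varpi_r$.
\end{lem}

\pf Put $\mu=\wt(b)$, and let $\chi_b$ be the coordinate function of $G(b)$ on
$V|_1$. Suppose that $i$ is inactive at $b$. By \eqref{G1}, $\chi_b$ kills
$f_iV|_1$ if $\mu(h_i)\ge0$, and kills $e_iV|_1$ if $\mu(h_i)\le0$. By
\eqref{G2}, the standard lift of $s_i$ carries $\chi_b$ to $\pm\chi_{S_ib}$.
Following the powers of $\bi$, we find that
\begin{equation}\label{kill}
\chi_b(\g_{-\beta}V|_1)=0\quad\text{if }(\beta,\mu)\ge0,
\end{equation}
whenever $\beta$ or $-\beta$ is a positive real root pairing positively with
$\gamma$. Some power of $t_\gamma$ fixes $b$. Conjugating by it extends
\eqref{kill} to all real roots $\beta$ with $(\gamma,\beta)\ne0$.

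Choose a closed chamber containing $\mu$, and let $\eta$ be the element of
$W\varpi_r$ in it. Let $\mathfrak m$ be the sum of the real root spaces whose
classical part is negative for this chamber. The Lie algebra $\mathfrak m$ is
generated by the root spaces lying over the negatives of the simple classical
roots. By Proposition \ref{known}(a) and the Poincar\'e-Birkhoff-Witt theorem,
$V|_1=U(\mathfrak m)w_\eta$.

If no simple root is orthogonal to $\gamma$, then $\chi_b$ kills
$\mathfrak mV|_1$, so $\mu=\eta$. Otherwise let $\alpha$ be that simple root.
Then $\chi_b$ kills $\mathfrak uV|_1$, where $\mathfrak u$ is the ideal of
$\mathfrak m$ spanned by the root spaces not lying over multiples of $\alpha$. So
$\mu=\eta-k\alpha$ for an integer $k\ge0$. In this case $n\ge2$, and admissibility
gives $\langle\alpha^\vee,\eta\rangle\le1$. Since
$\langle\alpha^\vee,\mu\rangle\ge0$, we get $k=0$. \qed

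\medskip
For $\mathbf x=(x_1,\dots,x_\ell)$, let $\cV[\mathbf x]$ be the sum of the spaces
$V_{\mu_1}\ot\cdots\ot V_{\mu_\ell}$ with $(\gamma,\mu_j)=x_j$ for all $j$. Order
the sequences $\mathbf x$ lexicographically.

\begin{lem}\label{sorted}
Let $y\in M$ be a nonzero weight vector, and let $\mathbf x$ be the largest
sequence for which $y$ has a nonzero component in $\cV[\mathbf x]$. Then
$x_1\ge\cdots\ge x_\ell$.
\end{lem}

\pf Suppose $x_j<x_{j+1}$. Since $a_{j+1}/a_j=p^2$, the vector space $M$ lies in
$V^{\ot(j-1)}\ot W^{r,2}\ot V^{\ot(\ell-j-1)}$. Apply coordinate functions to the
factors other than the $j$th and $(j+1)$st, chosen so that the
$\mathbf x$-component of $y$ survives. We obtain a nonzero vector of $W^{r,2}$.
All its components $(x',x'')$ satisfy $x'+x''=x_j+x_{j+1}$ and $x'\le x_j$, hence
$x'<x''$. A suitable multiple of it specializes at $q=1$ to a nonzero tensor with
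the same property. This tensor is not symmetric, which contradicts
Lemma \ref{sym}. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{contract}.}
Iterating \eqref{Theta}, we see that $T$ on $\cV$ is the tensor product of the
operators $T$ on the factors, plus correction terms. In a correction term, each
partial sum $\mu_1+\cdots+\mu_j$ changes by a nonnegative combination of the
roots $s_{i_m}\cdots s_{i_{k+1}}\alpha_{i_k}=-t_\gamma\beta_k$, and at least one
combination is nontrivial. These roots pair negatively with $\gamma$. Hence the
correction terms strictly lower $\mathbf x$.

On the weight space $V\langle a\rangle_\nu$, the operator $T$ is
$a^{-(\gamma,\nu)}$ times the corresponding operator on $V_\nu$. By
Lemma \ref{sorted}, every eigenvalue of $\hT$ on $M_\mu$ therefore has valuation
\begin{equation}\label{three}
\sum_j\val(\tau_j)+\Big(\sum_j\kappa(\mu_j)-\kappa(\mu)\Big)
+d\sum_j(\ell+1-2j)x_j.
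\end{equation}
Here $\mu=\sum\mu_j$, the numbers $x_j=(\gamma,\mu_j)$ are weakly decreasing, and
$\tau_j$ is an eigenvalue of $\hT$ on $V_{\mu_j}$. All three terms are
nonnegative: the first because $\hT$ preserves the crystal lattice of $V$, the
second because $\kappa$ is subadditive, and the third by pairing $j$ with
$\ell+1-j$.

Suppose that \eqref{three} is zero. Then $\hT$ is not nilpotent modulo $q$ on
$V_{\mu_j}$, so $\mu_j\in W\varpi_r$ by Lemma \ref{Vlem}. The second term
vanishes, so no hyperplane $\beta^\perp$ with $(\gamma,\beta)\neq0$ strictly
separates two of the $\mu_j$. If $\gamma$ is regular, any two of the $\mu_j$ lie
in a common closed chamber. They are then equal, and $\mu\in W\xi$. If $\gamma$
is subregular and orthogonal to $\alpha$, two distinct $\mu_j$ lie in closed
chambers separated only by $\alpha^\perp$, so they are exchanged by $s_\alpha$.
Thus the $\mu_j$ take at most two values, and such a pair of values is conjugate
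to $(\varpi_r,\varpi_r-\alpha_r)$. So $\mu$ is an edge weight. \qed

\medskip
Call an element of $\Q((q))$ {\it positive} if its leading term is $aq^{2k}$ with
$a>0$ and $k\in\Z$. We will use the formula
\begin{equation}\label{norm}
(f_i^{(k)}v,f_i^{(k)}v)=q_i^{k(l-k)}\begin{bmatrix}l\\k\end{bmatrix}_i(v,v)
\in(1+q\A_0)(v,v),
\end{equation}
where $v$ is as in \eqref{hatT}. The $i$-string components of a vector are
mutually orthogonal. Also, the weights in the interior of a string are strictly
shorter than those at its ends.

\begin{prop}\label{pos}
For every nonzero $y\in M$, the value $(y,y)$ is positive.
\end{prop}

\pf It suffices to treat $y\in M_\mu$. We use descending induction on $|\mu|$.
If $\mu\in W\xi$, then $M_\mu$ is spanned by a vector of norm $1$. Otherwise take
$\gamma$ regular and put $Q(y)=(y,y)-(\hT y,\hT y)$. By \eqref{hatT} and
\eqref{norm}, $Q(y)$ is a sum of terms $a\,(v,v)$, where $a\in1+q\A_0$ and $v$ has
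weight longer than $\mu$. So $Q(y)$ is positive or zero. By
Proposition \ref{contract}, $\hT^ky\to0$ in the $q$-adic topology. Hence
$$(y,y)=\sum_{k\ge0}Q(\hT^ky)$$
is positive or zero. A nondegenerate semidefinite form is definite. \qed

\medskip
It follows from Proposition \ref{pos} and \eqref{norm} that
$L=\{y\in M\mid(y,y)\in\A_0\}$ is a crystal lattice. The induced form on $L/qL$
is positive definite, and $\te_i$ and $\tf_i$ are adjoint partial isometries for
it.

Let $\A'$ be obtained from $\A$ by inverting all the $[k]_i$. Then
$\A'\subset\Z((q))$, and $\A'M_\A$ is stable under passing to string components.
The image of $L\cap\A'M_\A$ in $L/qL$ is thus an integral lattice, stable under
the Kashiwara operators. Let $\cB$ be its set of vectors of norm $1$.

\begin{cor}\label{signed}
The set $\cB$ is the union of an orthonormal basis of $L/qL$ and its negative,
and $\cB\cup\{0\}$ is stable under the Kashiwara operators. Under the hypotheses
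of Proposition \ref{contract}, every element of $\cB$ of weight $\mu$ is blocked
by a power of $\bi$.
\end{cor}

\pf In a positive definite integral lattice, a vector of norm $1$ is not a sum of
two nonzero orthogonal vectors. Two such vectors are orthogonal or equal up to
sign. So each $b\in\cB$ has a definite weight and definite values $\ve_i(b)$, and
$\cB\cup\{0\}$ is stable.

The orthogonal complement $C$ of $\cB$ is also stable. Suppose $C\ne0$, and let
$\mu$ be a longest weight of $C$. The vectors of $C$ with weights in $W\mu$ lie at
the ends of all their strings. Hence $\hT$ induces an automorphism of $C_\mu$.
Proposition \ref{contract} gives $\mu\in W\xi$. But these weight spaces are
spanned by elements of $\cB$, so $C=0$. The last assertion holds because $\hT$ is
nilpotent on $L_\mu/qL_\mu$. \qed

\section{Global Basis of $W^{r,\ell}$}

A {\it lift} of $b\in\cB$ is a bar-invariant weight vector $x\in M_\A\cap L$ with
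$x\equiv b$ modulo $qL$. For each weight $\nu$, we will choose a set
$B_\nu\subset\cB$ containing one element of each pair $\pm b$ of that weight. The
choice will satisfy the following conditions, where $B=\bigcup B_\nu$.
\begin{itemize}
\item[(H1)] $M_{\A,\nu}$ has an $\A$-basis consisting of lifts $G(b)$ of the
elements $b\in B_\nu$.
\item[(H2)] $\te_i^{\max}b\in B$ for all $b\in B_\nu$ and $i\in I$.
\end{itemize}
Since $b$ and $\tf_ib$ have the same image under $\te_i^{\max}$, (H2) says that
$(L,B)$ is a crystal basis. By Corollary \ref{signed}, its extremal elements have
weights in $W\xi$. So (H1) and (H2) prove that $M$ is good.

We use descending induction on the length of the weight. Fix an orbit $W\mu$,
call a weight {\it long} if it is longer than $\mu$, and assume (H1) and (H2) for
long weights.

\begin{lem}\label{correct}
Let $N$ be the $\A$-span of lifts $g_1,\dots,g_m$ of pairwise orthogonal elements
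of $\cB$. Let $x\in M_\A$ be bar-invariant, and suppose that its orthogonal
projection $y$ to $(KN)^\perp$ lies in $L$. Then $x+N$ contains a unique
bar-invariant vector congruent to $y$ modulo $qL$. Moreover, $N\cap qL$ contains
no nonzero bar-invariant vector.
\end{lem}

\pf The Gram matrix of the $g_k$ has entries in $\Z[q]$ and is the identity at
$q=0$. So $x-y=\sum c_kg_k$ with $c_k\in\Z((q))$. Subtract $\sum c_k'g_k$ from
$x$, where $c'_k\in\A$ is bar-invariant and agrees with $c_k$ in degrees $\le0$.
The other assertions hold because $q\Z[q]$ has no nonzero bar-invariant element.
\qed

\medskip
For $J\subsetneq I$, let $U_J$ be the subalgebra generated by the Cartan part and
the $e_j,f_j$ with $j\in J$. Let $N_J$ be the $U_{J,\A}$-submodule generated by
the long weight spaces of $M_\A$. The {\it $J$-component} of $b\in\cB$ is its
orbit under the $\te_j,\tf_j$ with $j\in J$. It is the crystal of a simple
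$U_J$-module, and we denote its highest element by $b^J$.

\begin{lem}\label{NJ}
The module $N_J$ has an $\A$-basis consisting of lifts of those $b\in\cB$, taken
up to sign, for which $b^J$ has long weight.
\end{lem}

\pf List the long $J$-dominant weights $\nu_1,\nu_2,\dots$ in order of
nonincreasing length. Let $N^k$ be generated over $U_{J,\A}$ by
$M_{\A,\nu_1},\dots,M_{\A,\nu_k}$. The $T_j^{\pm1}$ with $j\in J$ preserve $N^k$,
so the last of these modules is $N_J$. Also, $KN^k$ is the sum of the isotypic
components with highest weights $\nu_1,\dots,\nu_k$.

Suppose that $N^{k-1}$ has a basis of the required kind, and put $\nu=\nu_k$. Its
basis vectors of weight $\nu$ are among the $\pm G(b)$, by (H1) and the uniqueness
in Lemma \ref{correct}. Let $b\in B_\nu$ be one of the remaining elements. The
projection $v_b$ of $G(b)$ to $(KN^{k-1})^\perp$ is a $J$-highest vector
congruent to $b$. For $j\in J$, the vectors $e_j^{(m)}G(b)$ with $m>0$ and
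$f_j^{(m)}G(b)$ with $m>\nu(h_j)$ have weights longer than $\nu$, so they lie in
$N^{k-1}$.

Hence $N^k/N^{k-1}$ is spanned by the vectors $PG(b)$, where $P$ runs over the
global basis elements of $U_J^-$ that do not kill $v_b$. The projections $Pv_b$
lie in $L$ and reduce to the distinct elements of the $J$-component of $b$.
Lemma \ref{correct} turns the $PG(b)$ into lifts of these elements. \qed

\medskip
Let $b\in\cB$ have weight in $W\mu$. A {\it marking} of $b$ is a pair consisting
of a lift of $b$ and a sign. If $b$ is not extremal in its $J$-component, then
$b^J$ has long weight. In that case the {\it $J$-marking} of $b$ consists of its
unique lift in $N_J$ and the sign $\epsilon$ for which $\epsilon b^J\in B$.

If $i$ is inactive at $b$, a marking $(x,\epsilon)$ of $b$ can be
{\it transported} to a marking $(x',\epsilon)$ of $S_ib$. Put $m=\wt(b)(h_i)$.
Then $x'$ is obtained by applying Lemma \ref{correct}, with $N=N_{\{i\}}$, to
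$f_i^{(m)}x$ if $m\ge0$ and to $e_i^{(-m)}x$ if $m\le0$. Transporting twice gives
back $(x,\epsilon)$, by uniqueness.

If a word blocks $b$, consider the first step at which an index $i$ is active.
Take the $\{i\}$-marking there and transport it back to $b$. We call the result
the marking {\it defined by} the word.

\begin{lem}\label{braid}
Whether a reduced word blocks $b$, and the marking it then defines, depend only on
the element of $W$ that it represents.
\end{lem}

\pf It suffices to consider a braid move on a pair $J=\{i,j\}\subsetneq I$. We may
assume that no earlier step is active. Let $b'$ be the element reached just
before the move. The elements $S_yb'$, for $y\in W_J$, are placed at the vertices
of a polygon, and the two sides of the move are its two halves. Choose opposite
vertices $y_+$ and $y_-$ at which the weight is $J$-dominant and $J$-antidominant.

{\bf Case 1.} Suppose that $b'$ is extremal in its $J$-component. Then no step in
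the polygon is active. The two paths from $y_+$ to $y_-$ give monomials in divided
powers of $f_i$ and $f_j$ that are equal by the Verma identities
\cite[39.3]{Lu}. So the two transports of a lift differ by a bar-invariant element
of $N_J\cap qL$, which is zero. Transport around the polygon is therefore trivial.

{\bf Case 2.} Suppose that $b'$ is not extremal in its $J$-component. We claim
that each half of the polygon contains an active step. Consider a half with none.
If $y_+$ or $y_-$ is an interior vertex of it, then the element there is
$J$-highest or $J$-lowest, and $b'$ is extremal. Otherwise the half joins $y_+$ to
$y_-$. Its steps are then the operators $\tf^{\max}$ along a reduced word for the
longest element of $W_J$. They end at the $J$-lowest element, and again $b'$ is
extremal. This proves the claim.

At an active step with index $k\in J$, the $\{k\}$-marking equals the $J$-marking.
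For the lift this follows from $N_{\{k\}}\subset N_J$. For the sign it follows
from (H2), since $b'^J$ is reached from any element of its component by operators
$\te^{\max}$. Transport preserves $J$-markings. So both words define the marking
obtained by transporting the $J$-marking of $b'$. \qed

\medskip
We now prove (H1) and (H2) for the weights in $W\mu$.

\medskip
{\bf Case 1.} Suppose that $\g\ne A_2^{(2)}$ and that $\mu$ is an edge weight.
This covers all weights when $\g=A_1^{(1)}$.

Write $\mu=k\eta+(\ell-k)\eta'$, where $(\eta,\eta')$ is conjugate to
$(\varpi_r,\varpi_r-\alpha_r)$. The segment $[\eta,\eta']$ is an edge of the
weight polytope of $V$ and contains no other weight of $V$. So $\cV_\mu$ is
spanned by tensor products of $w_\eta$ and $w_{\eta'}$. Lemma \ref{sym} gives
$\dim M_\mu\le1$.

Call a vector of $M_{\A,\mu}$ {\it normalized} if it is bar-invariant, its norm
lies in $1+q\A_0$, and its nonzero coordinates in these tensors are powers of $q$.
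Such a vector is unique and generates $M_{\A,\mu}$. For $i\in I$ there are two
possibilities.
\begin{itemize}
\item[(i)] The numbers $\eta(h_i)$ and $\eta'(h_i)$ do not have opposite signs.
Then a normalized vector of weight $\mu$ lies at an end of its $i$-string, and the
vector at the other end is normalized.
\item[(ii)] After exchanging $\eta$ and $\eta'$ if necessary,
$\eta-\eta'=\alpha_i$. Then all the vectors $f_i^{(m)}w_\eta^{\ot\ell}$ with
$0\le m\le\ell$ are normalized.
\end{itemize}
Both statements follow from the coproduct formula and \eqref{norm}. Starting from
$w$, they produce a normalized vector in every edge weight space. Let $B_\mu$
consist of its residue. Then (H1) holds, and (i) and (ii) give (H2).

\medskip
{\bf Case 2.} Suppose that $n\ge2$ and that $\mu$ is not an edge weight.

Let $b\in\cB$ have weight in $W\mu$, and let $\gamma$ be regular or subregular. By
Corollary \ref{signed} and Lemma \ref{braid}, the elements $t_{k\gamma}$ with
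$k\gg0$ define a marking $g(b,\gamma)$ of $b$. Suppose that $\gamma$ and $\gamma'$
lie in one closed chamber. Then $t_{k\gamma+k\gamma'}$ has a reduced word
beginning with one for $t_{k\gamma}$, and another beginning with one for
$t_{k\gamma'}$. Hence $g(b,\gamma)=g(b,\gamma')$. Adjacent chambers have a
subregular vector on their common wall. So $g(b,\gamma)$ does not depend on
$\gamma$. Write it as $(G(b),\epsilon(b))$, and put $b$ in $B$ when
$\epsilon(b)=1$.

Given $i\in I$, choose $\gamma$ regular with $(\gamma,\alpha_i)>0$. Then
$t_\gamma$ has a reduced word beginning with $i$. If $i$ is active at $b$, the
marking of $b$ is its $\{i\}$-marking. If $i$ is inactive, move the first letter
of the word to the end. This gives a reduced word for $t_{s_i\gamma}$, so the
markings of $b$ and $S_ib$ correspond under transport. In both cases (H2) follows.

For (H1), let $X$ be the $\A$-span of the $G(b)$ with weight in $W\mu$. For each
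$i$, it contains the part of $N_{\{i\}}$ with weights in $W\mu$. It is also stable
under the divided power of $e_i$ or $f_i$ that takes weight $\nu$ to weight
$s_i\nu$. The extremal vector $w$ gives a surjection
$\pi:U_\A u_\xi\to M_\A$. Let $b$ be an element of the crystal of $V(\xi)$ whose
weight lies in $W\mu$ modulo $\delta$. If $i$ is active at $b$, then
$\pi G(b)\in N_{\{i\}}$ by \eqref{G1}. If $i$ is inactive and
$\pi G(S_ib)\in X$, then $\pi G(b)\in X$ by \eqref{G2}. By
Proposition \ref{known}(c), some word blocks $b$. Hence $\pi G(b)\in X$ for all
such $b$, and (H1) follows.

\medskip
{\bf Case 3.} Suppose that $\g=A_2^{(2)}$. We prove (H1) for all weights first,
and choose the signs afterwards. Lemmas \ref{correct} and \ref{NJ} use only (H1).

Here $q_0=q$, $q_1=q^4$, $p=q^2$ and $i_*=1$. The module $V$ has basis
$v_0,v_1,v_2$ with $v_m=e_0^{(m)}v_0$, $f_0v_0=0$ and $f_1v_0=v_2$. The vector
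$v_1$ is killed by $e_1$ and $f_1$. For $\mathbf m\in\{0,1,2\}^\ell$, put
$$v_{\mathbf m}=q^{\sum_{i<j}m_i(2-m_j)}\,v_{m_1}\ot\cdots\ot v_{m_\ell}.$$
Then $x_k=e_0^{(k)}w$ is the sum of the $v_{\mathbf m}$ with $\sum m_j=k$. It is a
lift of an element $b_k\in\cB$ of weight $(\ell-k)\varpi_1$.

Let $0\le k\le\ell$ and $0\le j\le\ell-k$. The vector $f_1^{(j)}x_k$ involves only
tensors with at most $k$ factors $v_1$. Those with exactly $k$ such factors have
powers of $q$ as coefficients. Since $\dim M\le\binom{\ell+2}2$ by
Lemma \ref{sym}, these vectors form an $\A$-basis of $M\cap\cV_\A$, and hence of
$M_\A$.

We claim that $\ve_1(b_k)=0$ for $k\le\ell$. Put
$\sigma_j=\sum_{i<j}(1-m_i)-\sum_{i>j}(1-m_i)$. By the coproduct formula, when
$\sum m_j=k-2$ the coefficient of $v_{\mathbf m}$ is
$\sum_{m_j=0}p^{\sigma_j}$ in $e_1x_k$, and is $\sum_{m_j=2}p^{\sigma_j}$ in
$e_0^{(k-4)}f_1w$. The difference telescopes along the lattice path with steps
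$1-m_j$. We obtain
\begin{equation}\label{A22}
e_1x_k=\frac{p^{\ell-k+2}-p^{-(\ell-k+2)}}{p-p^{-1}}\,x_{k-2}+e_0^{(k-4)}f_1w,
\end{equation}
where terms with a negative index are zero. For $k\ge4$, write $f_1w=w'+ax_2$ with
$w'\in L$ and $f_0w'=0$. The case $k=2$ of \eqref{A22} gives
$\val(a)=\val(f_1w,x_2)=2\ell-2$. Since
$e_0^{(k-4)}x_2\in q^{-2(k-4)}L$, the last term of \eqref{A22} lies in $L$. Thus
$e_1x_k\in q^{-2(\ell-k+1)}L$. If $\ve_1(b_k)>0$, then $e_1x_k$ would have a pole
of order at least $4(\ell-k+1)$ relative to $L$. This proves the claim.

For $\mu=(\ell-k)\varpi_1$, the basis found above shows that the weight spaces of
$M_\A$ of weights $\mu$ and $-\mu$ are generated, modulo $N_{\{1\}}$, by $x_k$ and
by its transport. So (H1) follows from Lemma \ref{NJ}.

To choose signs, we specialize at $q=1$. The dual of $M|_1$ is the space of forms
of degree $\ell$ in the coordinates $X_0,X_1,X_2$ of $V|_1$. Put
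$Q=X_0X_2-X_1^2$. A weight space of forms has a basis
$$X_s^aX_1^jQ^m\qquad(j+2m=\ell-a),$$
with $s\in\{0,2\}$ and $a$ fixed. Its filtrations by the length of $1$-strings and
of $0$-strings are the filtrations by powers of the invariants $X_1$ and $Q$. They
are opposite complete flags. The basis dual to the $G(b)$ is compatible with both
flags, by \eqref{G1}, whose proof does not involve signs. So it consists of
multiples of these monomials. Choose $B$ so that all the multiples are positive.
Composing a monomial with the highest power of $f_1$ that does not kill it gives a
positive multiple of $X_0^{a+2m}X_1^j$. For $f_0$ we get a positive multiple of
$X_2^{a+j}Q^m$. By \eqref{G2}, this is (H2).

\medskip
This completes the induction, and $M$ is good.

\section{Perfectness}

We first treat the weight $\ell\La_0$.

\begin{lem}\label{base}
There is exactly one $b_0\in B$ with $\ve(b_0)\le\ell\La_0$. It satisfies
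$\ve(b_0)=\ell\La_0$ and $\vp(b_0)=\ell\La'$.
\end{lem}

\pf For $b$ of weight $\mu$, the condition $\ve(b)\le\ell\La_0$ is equivalent to
$\vp(b)\le\nu$, where $\nu=\ell\La_0+\mu$. So we may assume that $\nu$ is
dominant. By \eqref{G1}, the number of such $b$ is the dimension of the part of
weight $\mu$ of $M|_1/\sum_ie_i^{\nu(h_i)+1}M|_1$. By Lemma \ref{sym}, it is at
most the corresponding dimension for $D_\ell$.

A homogeneous functional on $D_\ell$, of weight $\nu$ modulo $\delta$, that kills
every $e_i^{\nu(h_i)+1}D_\ell$ is the same as a homomorphism of Borel modules from
$D_\ell$ to the simple $\g$-module with that highest weight. The module $D_\ell$
is obtained from its highest weight line by successively applying subalgebras
$U(\mathfrak{sl}_2)$. A weight-preserving map between integrable
$\mathfrak{sl}_2$-modules that commutes with $e$ also commutes with $f$. So the
homomorphism is determined by the image of the highest weight vector, and this
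image is singular. Hence there is at most one $b_0$, and $\nu=\ell\La'$.

By Proposition \ref{Dem}(a), the crystal of $V$ has an element with
$\ve\le\La_0$. It has $\ve=\La_0$, since the crystal has no isolated vertex. Let
$\chi$ be its coordinate function on $V|_1$. Then $\chi^{\ot\ell}$ kills the
images of $f_0^{\ell+1}$ and of the $f_i$ with $i\ne0$. The orbit of
$w_{\varpi_r}$ under the group generated by the $\exp(te_i)$ and $\exp(tf_i)$
spans $V|_1$. Choose $v$ in this orbit with $\chi(f_0v)\ne0$. Then
$v^{\ot\ell}\in M|_1$, and
$$\chi^{\ot\ell}(f_0^\ell v^{\ot\ell})=\ell!\,\chi(f_0v)^\ell\ne0.$$
By \eqref{G1}, there is an element $b_0$ with $\ve(b_0)=\ell\La_0$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{KR}.}
It remains to prove perfectness. Fix $k\le\ell$. For the crystal $B'$ of a good
module, define a matrix indexed by the dominant weights of level $k$ modulo
$\delta$:
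$$\mathsf N_{B'}(\la,\nu)=\#\{b\in B'\mid\ve(b)\le\la,\ \la+\wt(b)=\nu\}.$$
The tensor product rule gives
$\mathsf N_{B'\ot B''}=\mathsf N_{B'}\mathsf N_{B''}$. So these matrices commute,
by Proposition \ref{known}(b).

Let $\mathsf A$ be the sum of the $\mathsf N_{B'}$ over the fundamental modules
and their twists by all diagram automorphisms. The extremal elements show that
$\mathsf A(\la,\la\pm\varpi_i)>0$ whenever both weights are dominant. Every $\la$
is joined to $k\La_0$ by such steps, so $\mathsf A$ is irreducible. Let $x$ and
$x'$ be its positive right and left Perron-Frobenius eigenvectors. They are
invariant under diagram automorphisms. Since $\mathsf N=\mathsf N_B$ commutes with
$\mathsf A$, we have $\mathsf Nx=\theta x$ and $x'\mathsf N=\theta x'$ for some
$\theta$.

If $k<\ell$, the row $k\La_0$ of $\mathsf N$ is zero by Lemma \ref{base}. So
$\theta=0$ and $\mathsf N=0$. Hence $\ve(b)(c)\ge\ell$ for all $b\in B$.

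If $k=\ell$, the same lemma gives $\theta=x(\ell\La')/x(\ell\La_0)=1$. So
$\mathsf N(\la,\nu)>0$ implies $x(\la)\ge x(\nu)$. The numbers
$x'(\la)\mathsf N(\la,\nu)x(\nu)$ form a flow that is conserved at each vertex.
Every edge therefore lies on a cycle, along which $x$ must be constant. Now
$\mathsf Nx=x$ shows that every row of $\mathsf N$ has sum $1$. The same argument
with $x'$ applies to the columns. Thus $\mathsf N$ is a permutation matrix, which
gives the two required bijections. \qed

\section{Young Walls and the Fock Space Representation}

Let $\la$ be a dominant integral weight of level $\ell\ge1$. Choose an admissible
node $r$, and keep $M=W^{r,\ell}$. Let $M_\aff$ and $B_\aff$ be the affinizations,
and let $z$ be their automorphism of weight $\delta$. The {\it energy function}
$H:B_\aff\ot B_\aff\to\Z$ is constant on connected components, vanishes on
$b\ot b$ for extremal $b$, and satisfies
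$H(z^ib\ot z^jb')=H(b\ot b')+i-j$.

We call the elements of $B_\aff$ {\it columns}. Applying $\tf_i$ to a column adds
a block of color $i$. By perfectness there are columns $y_k^\circ$ $(k\geq0)$ with
$$\vp(y_0^\circ)\equiv\la \pmod{\Q\delta},\qquad
\vp(y^\circ_{k+1})=\ve(y^\circ_k),\qquad H(y^\circ_{k+1}\ot y^\circ_k)=1.$$
They form the {\it ground-state wall} $Y_\la=(\dots,y_1^\circ,y_0^\circ)$. Put
$\la_0=\la$ and $\la_{k+1}=\la_k-\wt(y_k^\circ)$. The columns $y_j^\circ$ with
$j\ge k$ form the ground-state wall $Y_{\la_k}$.

\begin{defi}{\rm
A {\it Young wall} on $Y_\la$ is a sequence of columns $Y=(\dots,y_1,y_0)$ with
$y_k=y_k^\circ$ for $k\gg0$. It is {\it proper} if $H(y_{k+1}\ot y_k)\ge1$ for all
$k$, and {\it reduced} if equality holds for all $k$. We write $\mathcal Z(\la)$
and $\mathcal Y(\la)$ for the sets of proper and of reduced walls.}
\end{defi}

Let $\hgt$ denote height in the root lattice. The net number of blocks added to
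the $k$th column is $|y_k|=\hgt(\wt y_k^\circ-\wt y_k)$. As in \cite{KK}, we write
$|Y|\unrhd|Z|$ if the {\it tail sums} satisfy
$\sum_{k\ge j}|y_k|\ge\sum_{k\ge j}|z_k|$ for all $j\ge0$. We write $|Y|\rhd|Z|$
if, in addition, one of these inequalities is strict. The set $\mathcal Z(\la)$ is
a crystal under the tensor product rule.

Let $N\subset M_\aff^{\ot2}$ be generated from $w\ot w$ by $U_q(\g)$ and the
symmetric Laurent polynomials in $z\ot1$ and $1\ot z$. Wedge products are taken
modulo $N$ in adjacent factors. The next theorem is proved in \cite[\S\S3--4]{KMPY}
under several hypotheses, which are verified for good modules in
\cite[\S12]{Kas02}. We use the order of tensor factors of \cite{Kas02}.

\begin{thm}\label{wedge}{\rm(\cite{KMPY,Kas02})}
Suppose that $M$ is good and that $B$ is perfect of level $\ell$.

{\rm(a)} If $H(b\ot b')\le0$, then $N$ contains a unique element of the form
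\begin{equation}\label{straight}
G(b)\ot G(b')-\sum_{H(b_1\ot b_1')>0}a_{b_1,b_1'}\,G(b_1)\ot G(b_1').
\end{equation}
The sum is finite, $a_{b_1,b_1'}\in\Q[q]$, and each term has
$0<\hgt(\wt b_1-\wt b)\le\hgt(\wt b'-\wt b)$.

{\rm(b)} There is a module $\F(\la)$ in the category $\mathcal O_{int}$, spanned
by the wedges $\cdots\wedge G(y_1)\wedge G(y_0)$ of the Young walls, in which the
wedges of the proper walls form a basis. The wedge product
$\omega:\F(\la_1)\ot M_\aff\to\F(\la)$ is $U_q(\g)$-linear, and
\begin{equation}\label{vac}
Y_{\la_{k+1}}\wedge G(b)=0\quad\text{if }H(y_{k+1}^\circ\ot b)\le0.
\end{equation}

{\rm(c)} The proper walls give a crystal basis of $\F(\la)$, with the tensor
product rule. The reduced walls form the component of $Y_\la$, and
$\F(\la)\cong\bigoplus_{m\ge0}V(\la-m\delta)^{\oplus P(m)}$, where $P(m)$ is the
number of partitions of $m$.
\end{thm}

We identify a wall with its wedge, and put
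$\mathcal L(\la)=\bigoplus_{Y\in\mathcal Z(\la)}\A_0Y$.

\begin{thm}\label{Fock}
Let $\g$ be of any affine type, and let $\la$ be any dominant integral weight of
positive level. Then $\F(\la)=\bigoplus_{Y\in\mathcal Z(\la)}KY$ is a
$U_q(\g)$-module with crystal basis $(\mathcal L(\la),\mathcal Z(\la))$, and
$$\F(\la)\cong\bigoplus_{m\ge0}V(\la-m\delta)^{\oplus P(m)}.$$
The divided powers act on the proper walls with coefficients in $\Z[q,q^{-1}]$.
Their action is computed in finitely many steps by the following rule.
\begin{itemize}
\item[(1)] Write $Y=Y_{\la_k}\wedge G(y_{k-1})\wedge\cdots\wedge G(y_0)$ and apply
the coproduct, using
\begin{equation}\label{fvac}
e_iY_{\la_k}=0,\qquad
f_i^{(m)}Y_{\la_k}=Y_{\la_{k+1}}\wedge G(\tf_i^my_k^\circ).
\end{equation}
\item[(2)] Discard the terms that vanish by \eqref{vac} or have a negative tail
sum. Rewrite the other improper terms by \eqref{straight}, leaving the ground-state
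part on the left untouched, and repeat.
\end{itemize}
\end{thm}

\pf By Theorem \ref{KR}, Theorem \ref{wedge} applies. Only the rule and its
integrality remain to be proved.

For \eqref{fvac}, take $k=0$. For $0\le m\le\la(h_i)$, the weight space of weight
$\la-m\alpha_i$ is one-dimensional, by the decomposition of $\F(\la)$. It is
spanned by the wall $Y_m=Y_{\la_1}\wedge G(\tf_i^my_0^\circ)$. In
$e_iG(\tf_i^my_0^\circ)$, the coefficient of $G(\tf_i^{m-1}y_0^\circ)$ is
$[\la(h_i)-m+1]_i$. The other terms cannot give proper walls, so they vanish by
\eqref{vac}. Hence $e_iY_m=[\la(h_i)-m+1]_iY_{m-1}$, and $Y_m=f_i^{(m)}Y_\la$ by
induction. For larger $m$, both sides of \eqref{fvac} are zero.

If the $j$th tail sum of a wall is negative, its tail has a weight that does not
occur in $\F(\la_j)$. So its wedge is zero. Each use of \eqref{straight} strictly
lowers one tail sum and preserves the others. Therefore step (2) terminates.

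It remains to show that $a_{b_1,b_1'}\in\Z[q]$. Let $E$ be the span of the
$G(b)\ot G(b')$ over $\A'\cap\A_0\subset\Z[[q]]$. It is stable under the Kashiwara
operators. Since $B\ot B$ is connected, every $x\in B_\aff^{\ot2}$ with $H(x)=0$
is obtained by Kashiwara operators from the residue of some $z^jw\ot z^jw$. So
there is $n_x\in N\cap E$ congruent to $x$ modulo $qE$. For $m>0$, the element
$(1\ot z^m+z^m\ot1)n_x$ of $N\cap E$ is congruent to the sum of $(1\ot z^m)x$,
which has energy $-m$, and $(z^m\ot1)x$, which has energy $m$. Let $E_+\subset E$
be spanned by the pairs of positive energy. We have shown that
$E\subset E_++N+qE$. Hence $E\subset E_++N+q^jE$ for all $j$. Straightening an
element of $q^jE$ gives coefficients in $q^j\A_0$. So $a_{b_1,b_1'}$ lies in
$\Z[[q]]\cap\Q[q]=\Z[q]$. \qed

\medskip
The rule depends on finitely many data. These are the action on the global basis
of $M$, constructed recursively in Section 4, and the relations \eqref{straight}
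of energy $0$, taken modulo $z\ot z$. The relations of negative energy follow from
them by multiplying by $1\ot z^m+z^m\ot1$. Each relation is the solution of a
finite linear system, since $N$ is the fixed space of the normalized $R$-matrix
\cite[\S1.1]{KMPY}. For $\ell=r=1$ in the types $A_n^{(1)}$, $A_{2n-1}^{(2)}$,
$D_n^{(1)}$, $A_{2n}^{(2)}$ and $B_n^{(1)}$, we recover the level $1$ Fock spaces
of \cite{KMPY}, which Kang and Kwon identify with theirs \cite[\S5]{KK}.

\section{Generalized Lascoux-Leclerc-Thibon Algorithm}

We realize $V(\la)$ as the submodule of $\F(\la)$ generated by $Y_\la$. Its global
basis consists of vectors $G(Y)$ with $Y\in\mathcal Y(\la)$. Kang and Kwon obtain
triangularity from ladders of blocks. We will remove one column at a time instead.

The module $V(\la_1)\ot M_\aff$ has Lusztig's bar involution, for which
\begin{equation}\label{bar}
\overline{v\ot y}-\overline v\ot\overline y\in
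\sum_iU^+e_i\overline v\ot M_\aff .
\end{equation}
It has a global basis $G(x)$ indexed by $x\in\mathcal Y(\la_1)\ot B_\aff$
(\cite[27.3]{Lu}, \cite[\S2]{Kas05}). For $x=Y'\ot y$, let $H(x)$ be the energy of
the last column of $Y'$ followed by $y$. This is constant on connected components.
If $H(x)\ge1$, then $x$ is a proper wall on $Y_\la$. It is reduced exactly when
$H(x)=1$.

\begin{lem}\label{omega}
If $H(x)\le0$, then $\omega(G(x))=0$. If $H(x)=1$, then $\omega(G(x))$ is the
global basis element of $V(\la)$ attached to the reduced wall $x$.
\end{lem}

\pf Let $g(x)$ denote the asserted value. The map $\omega$ preserves crystal
lattices, by Theorem \ref{wedge}, and so commutes with the Kashiwara operators
modulo $q$. It sends $G(x)$ to the wall $x$ modulo $q$ when $H(x)\ge1$. If
$H(x)\le0$, it sends $G(x)$ to zero modulo $q$. Indeed, by perfectness the highest
weight elements are the $Y_{\la_1}\ot z^jy_0^\circ$, of energy $1-j$. So applying
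operators $\te_i$ to $x$ eventually gives a weight that is not $\le\la$.

We use induction on the height of $\la-\wt(x)$. The lemma is trivial if
$\wt(x)\not\le\la$ or $x=Y_{\la_1}\ot y_0^\circ$. In the remaining cases
$k=\ve_i(x)>0$ for some $i$. Fix this $i$ and the weight, and use descending
induction on $k$. If $\wt(x)+k\alpha_i\not\le\la$, then $\omega(G(x))=0=g(x)$ by
\eqref{G1}, so the induction starts.

Apply $\omega$ to the expansion \eqref{G2} of $f_i^{(k)}G(\te_i^kx)$. Compare the
result with the expansion of $f_i^{(k)}g(\te_i^kx)$ in $V(\la)$. By the two
induction hypotheses, $\omega(G(x))-g(x)$ is a combination of the $g(x')$ with
$H(x')=1$ and the $\omega(G(x'))$ with $H(x')>1$. The coefficients are
bar-invariant Laurent polynomials. These vectors are congruent to distinct proper
walls, while $\omega(G(x))-g(x)\in q\mathcal L(\la)$. So all the coefficients
vanish. \qed

\begin{prop}\label{tri}
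For $Y\in\mathcal Y(\la)$, the vector $G(Y)-Y$ is a combination of proper walls
$Z$ with $|Y|\rhd|Z|$.
\end{prop}

\pf We argue for all $\la$ of level $\ell$ at once. We use induction on the least
$m$ such that $y_k=y_k^\circ$ for all $k\ge m$, the case $m=0$ being clear. Write
$Y=Y'\ot y_0$. Let $\F'\subset\F(\la_1)$ be spanned by the proper walls $Z'$ with
$|Y'|\unrhd|Z'|$. It is stable under the $e_i$, since neither removing blocks nor
straightening raises a tail sum.

A tail of a proper wall whose tail sum is at most $0$ is a ground-state wall. So
the induction hypothesis applies to every reduced wall $Z'$ in $\F'$, and gives
$G(Z')\in\F'$. These $G(Z')$ span $V(\la_1)\cap\F'$. To see this, expand a vector
of the intersection in the global basis. The walls whose coefficients have least
valuation lie in $\F'$, as one sees modulo $q$. Subtract the corresponding terms
and repeat.

Thus the span of these $G(Z')$ is stable under $U^+$ and under the bar involution.
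By \eqref{bar} and the usual triangular construction of the global basis,
$$G(Y'\ot y_0)=G(Y')\ot G(y_0)+\sum c_{Z',y}\,G(Z')\ot G(y),$$
where $|Y'|\unrhd|Z'|$ and $\wt Z'>\wt Y'$ in each term of the sum. Apply $\omega$
and Lemma \ref{omega}, and expand $G(Y')$ and the $G(Z')$ by the induction
hypothesis. We obtain $Y$ plus wedges of walls $Z$ with $|Y|\rhd|Z|$.
Straightening preserves this inequality. \qed

\medskip
We can now state the algorithm. Its correction step is that of \cite{LLT}, in the
modified form that is also used in \cite[\S7]{KK}. Begin with $G(Y_\la)=Y_\la$.
Fix a weight $\mu<\la$, and suppose that the global basis is known in all higher
weights. For each $i\in I$, treat the reduced walls $Y$ of weight $\mu$ with
$k=\ve_i(Y)>0$ in order of decreasing $k$, as follows.
\begin{itemize}
\item[(G.1)] Compute $C=f_i^{(k)}G(\te_i^kY)$ by the rule of Theorem \ref{Fock}.
List the reduced walls $Y_1,\dots,Y_m$ of weight $\mu$ with $\ve_i>k$, in such a
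way that $|Y_s|\rhd|Y_t|$ implies $s<t$.
\item[(G.2)] For $s=1,\dots,m$, let $\sum_ja_jq^j$ be the coefficient of $Y_s$ in
$C-\sum_{t<s}\gamma_tG(Y_t)$, and put
$\gamma_s=a_0+\sum_{j>0}a_{-j}(q^j+q^{-j})$.
\item[(G.3)] Output $C-\sum_s\gamma_sG(Y_s)$.
\end{itemize}

\begin{thm}\label{LLT}
Let $\g$ be of any affine type, and let $\la$ be any dominant integral weight of
positive level. Then {\rm(G.1)--(G.3)} compute the global basis element $G(Y)$ of
$V(\la)$ for every $Y\in\mathcal Y(\la)$, and
$$G(Y)=Y+\sum_{\substack{Z\in\mathcal Z(\la)\\|Y|\rhd|Z|}}G_{Y,Z}(q)Z,
\qquad G_{Y,Z}(q)\in q\Z[q].$$
\end{thm}

\pf We have $G(Y)\in U_\A Y_\la$ and $G(Y)\equiv Y$ modulo $q\mathcal L(\la)$. So
the formula follows from Theorem \ref{Fock} and Proposition \ref{tri}.

Every reduced wall other than $Y_\la$ has $\ve_i>0$ for some $i$, so it is treated
by the algorithm. By \eqref{G2}, $C=G(Y)+\sum_sc_sG(Y_s)$ with bar-invariant
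$c_s$, and the $G(Y_s)$ have already been computed. Suppose that $\gamma_t=c_t$
for all $t<s$. By triangularity, the coefficient examined in (G.2) is
$c_s+G_{Y,Y_s}(q)$. It agrees with $c_s$ in degrees $\le0$. Hence $\gamma_s=c_s$.
\qed

\begin{ex}{\rm
Let $\g=A_1^{(1)}$ and $\la=\La_0+\La_1$. Then $M=W^{1,2}$ has basis
$v_k=f_1^{(k)}v_0$ $(k=0,1,2)$, with $f_0^{(k)}v_2=z^{-k}v_{2-k}$ in $M_\aff$.
Every ground-state column is $v_1$. We write a wall by listing its columns to the
right of the ground-state part. The rule gives $f_1Y_\la=[v_2]$ and
$$f_0f_1Y_\la=[z^{-1}v_0,v_2]+q[z^{-1}v_1].$$
Applying $f_1$ produces the improper term $q[z^{-1}v_1,v_2]$. It is straightened by
$$f_0(v_2\ot v_2)=z^{-1}v_1\ot v_2+q^2v_2\ot z^{-1}v_1\in N.$$
No correction is needed, and for $Y=[v_2,z^{-1}v_0,v_2]$ we obtain
$$G(Y)=Y+(q-q^3)[v_2,z^{-1}v_1]+(q+q^3)[z^{-1}v_2].$$
The numbers of blocks in the columns of these three walls are $(1,1,1)$, $(1,2)$
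and $(3)$.}
\end{ex}

{\small
\begin{thebibliography}{99}

\bibitem{AK} T. Akasaka, M. Kashiwara, {\it Finite-dimensional representations of
quantum affine algebras}, Publ. RIMS {\bf 33} (1997), 839--867.

\bibitem{BN} J. Beck, H. Nakajima, {\it Crystal bases and two-sided cells of
quantum affine algebras}, Duke Math. J. {\bf 123} (2004), 335--402.

\bibitem{BS} R. Biswal, T. Scrimshaw, {\it Existence of Kirillov-Reshetikhin
crystals for multiplicity-free nodes}, Publ. RIMS {\bf 56} (2020).

\bibitem{Ch} V. Chari, {\it On the fermionic formula and the Kirillov-Reshetikhin
conjecture}, Int. Math. Res. Not. (2001), 629--654.

\bibitem{Fa} M. Fayers, {\it An LLT-type algorithm for computing higher-level
canonical bases}, J. Pure Appl. Algebra {\bf 214} (2010), 2186--2198.

\bibitem{FL} G. Fourier, P. Littelmann, {\it Weyl modules, Demazure modules,
KR-modules, crystals, fusion products and limit constructions}, Adv. Math.
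{\bf 211} (2007), 566--593.

\bibitem{FOS} G. Fourier, M. Okado, A. Schilling, {\it Perfectness of
Kirillov-Reshetikhin crystals for nonexceptional types}, arXiv:0811.1604.

\bibitem{HJKL} S. Han, Y. Jin, S.-J. Kang, D. Laurie, {\it Young wall models for
the level 1 highest weight and Fock space crystals of $U_q(E_6^{(2)})$ and
$U_q(F_4^{(1)})$}, arXiv:2402.15829.

\bibitem{HKOTY} G. Hatayama, A. Kuniba, M. Okado, T. Takagi, Y. Yamada,
{\it Remarks on fermionic formula}, Contemp. Math. {\bf 248} (1999), 243--291;
G. Hatayama, A. Kuniba, M. Okado, T. Takagi, Z. Tsuboi, {\it Paths, crystals and
fermionic formulae}, MathPhys Odyssey 2001, Birkh\"auser, 2002, 205--272.

\bibitem{He} D. Hernandez, {\it Kirillov-Reshetikhin conjecture: the general
case}, Int. Math. Res. Not. (2010), 149--193.

\bibitem{Ja} N. Jacon, {\it An algorithm for the computation of the decomposition
matrices for Ariki-Koike algebras}, J. Algebra {\bf 292} (2005), 100--109.

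\bibitem{Kac} V. G. Kac, {\it Infinite Dimensional Lie Algebras}, 3rd ed.,
Cambridge University Press, 1990.

\bibitem{KMN} S.-J. Kang, M. Kashiwara, K. C. Misra, T. Miwa, T. Nakashima,
A. Nakayashiki, {\it Perfect crystals of quantum affine Lie algebras}, Duke Math.
J. {\bf 68} (1992), 499--607.

\bibitem{KK} S.-J. Kang, J.-H. Kwon, {\it Fock space representations of quantum
affine algebras and generalized Lascoux-Leclerc-Thibon algorithm},
arXiv:math/0208204.

\bibitem{KL} S.-J. Kang, H. Lee, {\it Higher level affine crystals and Young
walls}, arXiv:math/0310430.

\bibitem{Kas94} M. Kashiwara, {\it Crystal bases of modified quantized enveloping
algebra}, Duke Math. J. {\bf 73} (1994), 383--413.

\bibitem{Kas02} M. Kashiwara, {\it On level-zero representations of quantized
affine algebras}, Duke Math. J. {\bf 112} (2002), 117--175.

\bibitem{Kas05} M. Kashiwara, {\it Level zero fundamental representations over
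quantized affine algebras and Demazure modules}, Publ. RIMS {\bf 41} (2005),
223--250.

\bibitem{KMPY} M. Kashiwara, T. Miwa, J.-U. H. Petersen, C. M. Yung, {\it Perfect
crystals and $q$-deformed Fock spaces}, Selecta Math. (N.S.) {\bf 2} (1996),
415--499.

\bibitem{KV} D. Kus, R. Venkatesh, {\it Twisted Demazure modules, fusion product
decomposition and twisted $Q$-systems}, arXiv:1409.1201.

\bibitem{LLT} A. Lascoux, B. Leclerc, J.-Y. Thibon, {\it Hecke algebras at roots
of unity and crystal bases of quantum affine algebras}, Comm. Math. Phys.
{\bf 181} (1996), 205--263.

\bibitem{La} D. Laurie, {\it Young wall realizations of level 1 irreducible
highest weight and Fock space crystals of quantum affine algebras in type E},
J. Algebra {\bf 661} (2025), 430--478.

\bibitem{Lu} G. Lusztig, {\it Introduction to Quantum Groups}, Birkh\"auser, 1993.

\bibitem{Na} K. Naoi, {\it Existence of Kirillov-Reshetikhin crystals of type
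$G_2^{(1)}$ and $D_4^{(3)}$}, J. Algebra {\bf 512} (2018), 47--65.

\bibitem{NS} K. Naoi, T. Scrimshaw, {\it Existence of Kirillov-Reshetikhin
crystals for near adjoint nodes in exceptional types}, arXiv:1903.11681.

\bibitem{OS} M. Okado, A. Schilling, {\it Existence of Kirillov-Reshetikhin
crystals for nonexceptional types}, Represent. Theory {\bf 12} (2008), 186--207.

\bibitem{Pr} A. Premat, {\it Fock space representations and crystal bases for
$C_n^{(1)}$}, arXiv:math/0307085.

\end{thebibliography}
}

\end{document}
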